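# The minimal symplectic area of arbitrary Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the minimal symplectic area of a closed Lagrangian of arbitrary topology by equivariant capacities with mod $p$ coefficients. This strengthens Zhou's finiteness theorem to inequalities that are sharp in many cases. In particular, for $n\ge2$ every closed Lagrangian in the ball $B^{2n}(1)$ has minimal area at most $1/2$. This proves the conjectured value of the Lagrangian capacity of the ball taken over all closed Lagrangians.

## 1. Introduction

Throughout, $(W^{2n},\omega)$ is a symplectically aspherical domain with $n\ge 2$. That is, $W$ is compact and connected, has convex contact type boundary, and satisfies $\omega|_{\pi_2(W)}=0$. Lagrangians are closed, connected and contained in the interior. Put
$$\Gamma=\omega(\pi_2(W,L))\subset\mathbb R,\qquad A_{\min}(L)=\inf\big(\Gamma\cap(0,\infty)\big)\in[0,\infty].$$
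For a star-shaped $X\subset\mathbb C^n$, let $C(X)$ be the supremum of $A_{\min}(L)$ over **all** Lagrangians $L\subset X$. Write $E(a_1,\dots,a_n)=\{\sum\pi|z_i|^2/a_i\le1\}$ and $B^{2n}(a)=E(a,\dots,a)$.

### 1.1. Previous results

* Chekanov [Ch] bounds $A_{\min}(L)$ by the displacement energy. Hence $C(B^{2n}(1))\le C(B^2(1)\times\mathbb C^{n-1})\le1$.
* Zhou [Zho, Theorem 1.3] proves that $A_{\min}$ is uniformly bounded on all Lagrangians if $SH^*(W)=0$. Here the coefficients should be $\mathbb Z$ or $\mathbb F_2$ unless $L$ is spin [GZ]. He proves the same for aspherical Lagrangians if $W$ is exact and has a $k$-semi-dilation. For the ball his bound is again $1$.
* Cieliebak and Mohnke [CM] prove the sharp bound $1/n$ for tori in $B^{2n}(1)$.
* Faisal and Li [FL] prove $A_{\min}(L)\le\inf_m c_m^{GH}(W)/m$, where $c^{GH}_m$ are the Gutt–Hutchings capacities. They assume that $W$ is Liouville with $c_1=0$ and that $L$ is oriented, spin and aspherical. Cant [Ca] proves a related bound on Reeb chords for a class of Legendrians that contains the aspherical ones but not the spheres of dimension at least two.

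The Faisal–Li inequality is false for general $L$. The capacity $C$ was proposed in [CM, Remark 1.6], and the equality $C(B^{2n}(1))=1/2$ is recorded as a conjecture in [FL, §1.2]. To my knowledge, the best previous upper bound was $1$.

### 1.2. New results

Let $\mathbb F$ be a field and put $T=\mathbb F[u,u^{-1}]/u\mathbb F[u]$. For $\xi\in H^*(W;\mathbb F)\otimes T$, let $\xi_d$ be the coefficient of $1\otimes u^{-d}$. For $b>0$, let $\iota_b$ be the canonical map from $H^*(W;\mathbb F)\otimes T$ to the $S^1$-equivariant symplectic homology of $W$ in action below $b$. Define
$$s_k(W;\mathbb F)=\inf\{b>0:\ \iota_b(\xi)=0\text{ for some }\xi\text{ with }\xi_{k-1}\neq0\}.$$
These variants of the capacities of [GH] have the following elementary properties.

* $s_k\le s_{k+1}$, because $\ker\iota_b$ is an $\mathbb F[u]$-module.
* $s_k(W;\mathbb Q)\le c^{GH}_k(W)$ when $W$ is Liouville.
* If $SH^*(W;\mathbb F)=0$, the equivariant theory also vanishes, so all $s_k(W;\mathbb F)$ are finite.
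* A $k$-semi-dilation over a ring $R$ provides $\xi\in\ker\iota_b$ with $\xi_0=1$, for some $b$. So $s_1(W;\mathbb F)<\infty$ for each quotient field $\mathbb F=R/\mathfrak m$.

Call $L$ **$\mathbb F$-admissible** if $\operatorname{char}\mathbb F=2$, or if $L$ is orientable and $w_2(L)$ vanishes on $\pi_2(L)$. Thus *every* $L$ is $\mathbb F_2$-admissible.

Call $L$ **split** if there is a homomorphism $\varphi:\pi_1(L)\to\Gamma$ with $\varphi(\partial D)=\omega(D)$ for all $D\in\pi_2(W,L)$. This holds whenever $\pi_1(L)\to\pi_1(W)$ is trivial. Thus *every* $L$ is split when $W$ is simply connected.

**Theorem A.** *Let $p$ be a prime and $L\subset W$ an $\mathbb F_p$-admissible Lagrangian.*

1. *$A_{\min}(L)\le s_{\lfloor (p-1)(n-1)/2\rfloor+1}(W;\mathbb F_p)$.*
2. *If $H_1(L;\mathbb F_p)\ne0$, then $A_{\min}(L)\le s_{\lfloor (p-1)(n-2)/2\rfloor+1}(W;\mathbb F_p)$.*
3. *If $L$ is split, then*
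$$A_{\min}(L)\le\frac1p\,s_{\lfloor (p-1)n/2\rfloor+1}(W;\mathbb F_p).$$

*In particular, if $W$ is simply connected, every Lagrangian satisfies $A_{\min}(L)\le\frac12s_{\lfloor n/2\rfloor+1}(W;\mathbb F_2)$.*

Call $L$ **$\mathbb F$-essential** if its fundamental class has nonzero image in $H_n(B\pi_1L;\mathbb F)$.

**Theorem B.** *Let $L\subset W$ be aspherical, or $\mathbb F$-admissible and $\mathbb F$-essential. Then $A_{\min}(L)\le s_1(W;\mathbb F)$. If $W$ is Liouville and $\operatorname{char}\mathbb F=0$, then $A_{\min}(L)\le s_m(W;\mathbb F)/m$ for every $m\geq1$.*

Theorem A(1) contains the first part of Zhou's theorem over $\mathbb Z$ and $\mathbb F_2$. Theorem B contains the second part, without exactness and for more Lagrangians. It also contains the Faisal–Li inequality, without the hypotheses on $c_1$, orientability and spin. The main new statement is Theorem A(3), which has the following consequences.

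**Corollary C.** *For $1\le k\le n$,*
$$C\big(B^{2k}(1)\times\mathbb C^{n-k}\big)=\begin{cases}1/2,&n<2k,\\ 1,&n\ge2k.\end{cases}$$
*In particular, $C(B^{2n}(1))=1/2$ for all $n\ge2$.*

**Corollary D.** *Let $a_1\le\dots\le a_n$. Let $C^{\rm spin}$ be the supremum of $A_{\min}$ over oriented spin Lagrangians in $E(a_1,\dots,a_n)$. Then*
$$\min_i\Big(\frac1{a_i}+\frac1{a_{n+1-i}}\Big)^{-1}\le C^{\rm spin}\le\frac n2\Big(\sum_i\frac1{a_i}\Big)^{-1}.$$
*The two bounds agree when $1/a_i+1/a_{n+1-i}$ is independent of $i$.*

**Corollary E.** *Let $X\subset B^{2n}(R)$ be a smooth star-shaped domain. Every closed Legendrian in $\partial X$ has a Reeb chord of length at most $R/2$. If $X$ is convex, contains $B^{2n}(1)$, and $R<2$, then this chord has distinct endpoints. For even $n$, the constant $2$ cannot be increased.*

Chords with distinct endpoints were known for all Legendrians in uniformly convex hypersurfaces when $n=2$ [Ca], and under a Morse–Bott hypothesis in higher dimensions [Ka].

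### 1.3. Method

We filter the equivariant symplectic homology of the compact set $L\subset W$ by action. Its graded pieces come from the loop space of $L$ and sit at the multiples of $A=A_{\min}(L)$ (§3). For split $L$ in characteristic $p$, the operator $u$ annihilates the pieces at $A,\dots,(p-1)A$ (§4). A variant of Steenrod's power construction shows that, for a specific $d$, the class $[L]\otimes u^{-d}$ is nonzero at level zero (§5). Hence $[L]\otimes u^{-(d+p-1)}$ survives until action $pA$.

The use of equivariant critical values of Hamiltonians concentrated near a Lagrangian goes back to Viterbo [V1]. Section 3 is an elementary case of the locality principle behind Groman's spectral sequence [Gr]. It replaces Zhou's truncated transfer map.

## 2. Standard Floer theory

This section lists the known results that we use. Coefficients are in $\mathbb F$.

### 2.1. Filtered equivariant Floer homology

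Let $M$ be the completion $\widehat W$ or the cotangent bundle $T^*L$. On $\widehat W$ we use contractible loops and the action
$$\mathcal A_H(\gamma)=\int_D\omega-\int_{S^1} H(\gamma)\,dt,$$
where $D$ is a capping disc. On $T^*L$ we use all loops and replace the first term by $\int\gamma^*\lambda_{\rm can}$. In that case all groups split over free homotopy classes $\alpha$.

Our Hamiltonians are autonomous and equal to $Br+C$ at infinity. Here $r$ is the radial coordinate and $B\geq0$ is not a Reeb period. Call $H$ *flat* if $B=0$.

Let $I=(a,b)$ have endpoints outside the action spectrum of $H$, which is closed and nowhere dense. For flat $H$ we also require $-C<a$, so the constant orbits at infinity lie below $I$, as in [BPS]. The $S^1$-equivariant Floer homology $HF^I(H)$ is then an $\mathbb F[u]$-module; see [V2, BO, GH, GG].

It is computed from complexes $CF^I\otimes T$ with differential $\partial+u\Delta+\cdots$. These use arbitrarily small perturbations of $H$, parametrized by the approximations $S^{2N+1}$ of $ES^1$. We use the usual untwisted orientation lines, so the sign of a trajectory depends only on its linearized operator.

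**(F1)** For $a<b<b'$ there is an exact triangle
$$HF^{(a,b)}\to HF^{(a,b')}\to HF^{(b,b')}\xrightarrow{\ \delta\ }HF^{(a,b)}.$$
For $H\le H'$, monotone homotopies give functorial continuation maps $HF^I(H)\to HF^I(H')$ compatible with these triangles. All these maps are $\mathbb F[u]$-linear.

**(F2)** Suppose that $H\le H'$ agree near all orbits of either Hamiltonian with action in $I$. Then continuation is an isomorphism. Indeed, its $u^0$ term is triangular with respect to action, with diagonal given by the stationary solutions.

**(F3)** If $H$ is $C^2$-small on the compact part and has small slope, then
$$HF^{(a,b)}(H)\cong H_*(\{-H<b\},\{-H<a\})\otimes T.$$
Continuation between such Hamiltonians corresponds to inclusion of pairs.

For compact $K\subset M$, following Floer and Hofer [FH], put
$$SH^I(K\subset M)=\varinjlim_{H|_K<0}HF^I(H).$$
This notation always refers to the equivariant theory. The triangles of (F1) pass to the limit. For $K'\subset K$, inclusion of the indexing sets gives a restriction map $SH^I(K\subset M)\to SH^I(K'\subset M)$ compatible with them.

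For $K=W$ this is the usual filtered equivariant symplectic homology. The map $\iota_b$ is
$$H^*(W)\otimes T=HF^{(-\infty,b)}(H_0)\to SH^{(-\infty,b)}(W\subset\widehat W),$$
where $H_0$ is any sufficiently small Hamiltonian that is negative on $W$ and has small positive slope.

### 2.2. Viterbo's theorem

Let $\mathcal L_\alpha$ be the component of the free loop space of $L$ in the class $\alpha$, with $\alpha=0$ denoting contractible loops. Let $S_\alpha$ be the $\alpha$-summand of the unfiltered equivariant symplectic homology of $T^*L$, and $S_\alpha^{\rm ne}$ its non-equivariant version. Let
$$c:H^*(L)\otimes T\to S_0$$
be the canonical map. There is a Gysin exact triangle [BO]
$$S^{\rm ne}_\alpha\xrightarrow{\ \mathsf E\ }S_\alpha\xrightarrow{\ u\ }S_\alpha\xrightarrow{\ \mathsf M\ }S^{\rm ne}_\alpha,\qquad \mathsf M\mathsf E=\Delta .$$
Every element of $S_\alpha$ is killed by a power of $u$.

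**(V1)** [Ab] There is an isomorphism $S_\alpha^{\rm ne}\cong H_*(\mathcal L_\alpha;\mathfrak o)$ for a rank one local system $\mathfrak o$. Up to sign, $\Delta$ corresponds to $x\mapsto\mathrm{rot}_*([S^1]\times x)$, where $\mathrm{rot}:S^1\times\mathcal L_\alpha\to\mathcal L_\alpha$ rotates loops. The map $H^*(L)\to S_0^{\rm ne}$ corresponds to Poincaré duality followed by the inclusion of constant loops. If $L$ is $\mathbb F$-admissible, then $\mathfrak o$ is trivial on $\mathcal L_0$.

**(V2)** If $L$ is $\mathbb F$-admissible, there is a map $\Theta:S_0\to H^{S^1}_*(\mathcal L_0)$ such that $\Theta\circ c$ is the map
$$H^*(L)\otimes T\cong H_*(L)\otimes H_*(BS^1)\to H_*^{S^1}(\mathcal L_0)$$
induced by the constant loops.

Statement (V2) is part of the equivariant form of Viterbo's theorem [V2, Zha], which is also used in [Zho]. We do not need $\Theta$ to be an isomorphism.

We recall why (V2) involves no restriction on the characteristic. The map $\Theta$ is the map of [Ab, Chapter 4] with a Borel parameter added. One takes pairs $(z,v)$, where $z$ is a half flow line in $S^{2N+1}$ and $v$ is a Floer half-cylinder for the data along $z$, with boundary on the zero section. One divides by the diagonal circle action and evaluates at the boundary in $S^{2N+1}\times_{S^1}\mathcal L_0$. This action is free and exactness excludes bubbling, so no denominators occur. For a small Hamiltonian whose critical set is a Morse–Bott minimum along $L$, the half-cylinders have zero energy and are constant. This gives the formula for $\Theta\circ c$.

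## 3. The action filtration of a Lagrangian

**Lemma 1.** *If $I$ is bounded, $SH^I(K\subset M)$ can be computed using only flat Hamiltonians.*

*Proof.* Let $H=Br+C$ at infinity, with $B>0$. For large $R$, choose a flat $H^R\le H$ that equals $H$ for $r\le R$, is a concave nondecreasing function of $r$ for $r\geq R$, and is constant for $r\ge R+1$.

Choose $g\in(0,B)$ so that $(B-g,B]$ contains no Reeb period. The orbits of $H^R$ in $\{r\ge R\}$ have action at most
$$(R+1)(B-g)-BR-C+C'.$$
Here $C'$ bounds the difference between capping area and period on the compact set of relevant Reeb orbits of period at most $B$. It is zero in the exact case. The displayed bound tends to $-\infty$ as $R\to\infty$. By (F2), $HF^I(H^R)\to HF^I(H)$ is an isomorphism for large $R$. So the limit over flat Hamiltonians surjects onto the full limit.

If $G\le H$ is flat, then $G\le H^R$ for large $R$. A class in $HF^I(G)$ that dies in $HF^I(H)$ therefore already dies in $HF^I(H^R)$. This proves injectivity. ∎

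Fix a metric on $L$, and let $\varrho$ be the fibre norm on $T^*L$.

**Lemma 2.** *If $0$ is not an endpoint of $I$, then $SH^I_\alpha(L\subset T^*L)$ equals $S_\alpha$ when $0\in I$, and vanishes otherwise.*

*Proof.* Consider convex functions $h(\varrho)$ that equal $-\epsilon$ near $\varrho=0$ and have slope $B$ for $\varrho\ge\epsilon/B$. As $\epsilon\to0$ and $B\to\infty$, they are cofinal among Hamiltonians negative on $L$. All their actions $\varrho h'-h$ lie in $[\epsilon,2\epsilon]$. ∎

Now let $L\subset W$. Let $\mathcal C$ be the set of free homotopy classes of loops in $L$ that are contractible in $W$. For $\alpha\in\mathcal C$, let $\omega(\alpha)\in\Gamma$ be the area of a capping disc. Abbreviate
$$P^I=SH^I(L\subset\widehat W).$$

**Proposition 3.** *Suppose $A_{\min}(L)>0$. There is $\hbar>0$ with the following properties.*

(a) *If $I$ has length less than $\hbar$ and endpoints outside $\Gamma$, there is an isomorphism of $\mathbb F[u]$-modules*
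$$P^I\cong\bigoplus_{\alpha\in\mathcal C,\ \omega(\alpha)\in I}S_\alpha .$$

(b) *For small $\eta>0$, the composition*
$$H^*(W)\otimes T\xrightarrow{\ \iota_\eta\ }SH^{(-\infty,\eta)}(W\subset\widehat W)\to P^{(-\eta,\eta)}\to S_0$$
*is $\xi\mapsto c(\xi|_L)$. The last arrow is the projection given by (a).*

*Proof.* (a) Scale the metric so that $U=\{\varrho\le1\}$ is a Weinstein neighbourhood of $L$ in the interior of $W$. Fix a compatible almost complex structure $J_0$ on the shell $N=\{1/2\le\varrho\le1\}$. By the monotonicity lemma, there is $\hbar>0$ such that every nonconstant $J_0$-holomorphic curve that is proper in the interior of $N$ and meets $\{\varrho=3/4\}$ has area at least $2\hbar$.

Consider Hamiltonians $H$ that are negative on $L$ and equal to a constant $C$, with $-C<\inf I$, outside a compact subset of $\{\varrho<1/2\}$. They can be regarded as functions on either $\widehat W$ or $T^*L$. In both manifolds they are cofinal among flat Hamiltonians negative on $L$.

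Their orbits with action in $I$ lie in $\{\varrho<1/2\}$. We make all perturbations in this region. We use almost complex structures on the two manifolds that agree on $U$ and equal $J_0$ on $N$ for all values of the parameters. Monotone homotopies are taken within the same class of Hamiltonians.

For a loop $\gamma\subset U$ in the class $\alpha\in\mathcal C$, Stokes' theorem gives
$$\mathcal A_H^{\widehat W}(\gamma)=\mathcal A_H^{T^*L}(\gamma)+\omega(\alpha).$$
So the generators on $\widehat W$ in the window $I$ correspond to the generators on $T^*L$ of class $\alpha\in\mathcal C$ in the windows $I-\omega(\alpha)$.

In either manifold, consider a trajectory contributing to the equivariant differential or to a continuation map in these windows. Its energy is at most the length of $I$ plus an arbitrarily small perturbation error, hence less than $2\hbar$. On $N$ the Hamiltonian vector fields vanish, so the trajectory is $J_0$-holomorphic there. It therefore cannot cross $N$, and it stays in $U$.

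The moduli spaces in the two manifolds thus coincide, together with their signs. We obtain $\mathbb F[u]$-linear isomorphisms
$$HF^I(H;\widehat W)\cong\bigoplus_{\alpha\in\mathcal C}HF_\alpha^{I-\omega(\alpha)}(H;T^*L)\tag{1}$$
that commute with continuation. Pass to the limit and apply Lemmas 1 and 2.

(b) Choose a $C^2$-small function $G(\varrho)$ that is a positive multiple of $\varrho^2$ near $L$, has positive derivative on $(0,1/4)$, and equals a constant $C_0>0$ for $\varrho\ge1/4$. Take $\eta<\frac12\min(C_0,\hbar,A_{\min}(L))$. Put $H_1=G-\eta/2$ and $I=(-\eta,\eta)$. In both manifolds, (F3) and excision give
$$HF^I(H_1)=H_*(U,\partial U)\otimes T=H^*(L)\otimes T.$$

On $T^*L$, dominate $H_1$ by a small Hamiltonian of positive slope that equals $H_1$ near $L$ and has no orbits away from $L$. Factoring through its Floer homology shows that $HF^I(H_1)\to SH^I_0(L\subset T^*L)=S_0$ is $c$. By (1), the map $HF^I(H_1)\to P^I\to S_0$ defined on $\widehat W$ is also $c$.

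On $\widehat W$, obtain $H_1'\ge H_1$ by adding a convex function of $r$ that vanishes on $W$ and has small positive slope. By (F2), $HF^I(H_1)\cong HF^I(H_1')$. Choose $H_0\le H_1'$ as in the definition of $\iota_\eta$, with values in $(-\eta,-\eta/2]$ on $W$ and no critical points outside $W$.

The map $H^*(W)\otimes T\to P^I$ factors through $HF^I(H_0)\to HF^I(H_1')$. By (F3), the latter is the natural map $H_*(W,\partial W)\to H_*(U,\partial U)$ tensored with $T$. This is Poincaré dual to restriction. ∎

## 4. The counting inequality

**Lemma 4.** *If the homology class of $\alpha$ is nonzero in $H_1(L;\mathbb F)$, then $u$ acts as zero on $S_\alpha$.*

*Proof.* Choose $\beta\in H^1(L;\mathbb F)$ with $\beta(\alpha)=1$. Let $\theta\in H^1(\mathcal L_\alpha)$ be its pullback under evaluation at $0\in S^1$. Then $\mathrm{rot}^*\theta=1\times\theta+g\times1$, where $g$ generates $H^1(S^1)$. By (V1) and naturality of the cap product, every homogeneous $y\in S_\alpha^{\rm ne}$ satisfies
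$$\theta\cap\Delta y=\pm\Delta(\theta\cap y)\pm y.$$
Hence $\ker\Delta=\operatorname{im}\Delta$.

Suppose that $x\in S_\alpha$ and $u^2x=0$. The Gysin triangle gives $ux=\mathsf Ey$ for some $y$, and $\Delta y=\mathsf M(ux)=0$. So $y=\Delta y'$ for some $y'$. Since $\mathsf E\mathsf M=0$, we get $ux=\mathsf E\mathsf M\mathsf Ey'=0$.

Thus $\ker u^2=\ker u$. Every element is killed by a power of $u$, so $u=0$. ∎

Say that $L$ has **property $N_d$** over $\mathbb F$ if $c(\xi)\ne0$ for every $\xi\in H^*(L)\otimes T$ with $\xi_d\ne0$.

**Proposition 5.** *Let $L\subset W$ have property $N_d$. Put $A=A_{\min}(L)$ and let $m\ge1$. Suppose that every $\alpha\in\mathcal C$ with $0<\omega(\alpha)<mA$ is nonzero in $H_1(L;\mathbb F)$. Then*
$$mA\le s_{d+m}(W;\mathbb F).$$
*For $m=1$, the hypothesis on $\mathcal C$ is vacuous.*

*Proof.* We may assume $A>0$. Then either $\Gamma=A\mathbb Z$, or $\Gamma=0$ and $A=\infty$. If the conclusion fails, there are $b\in(0,mA)\setminus\Gamma$ and $\xi\in\ker\iota_b$ with $\xi_{d+m-1}\ne0$.

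Take $\eta<b$ as in Proposition 3(b), and let $x\in P^{(-\eta,\eta)}$ be the image of $\xi$. Since $\iota_b\xi=0$, the class $x$ dies in $P^{(-\eta,b)}$. Therefore $x=\delta y$ for some $y\in P^{(\eta,b)}$.

Divide $(\eta,b)$ into finitely many intervals of length less than $\hbar$, with endpoints outside $\Gamma$. At most $m-1$ of them meet $\Gamma$. For these intervals $u$ annihilates $P^I$, by Proposition 3(a) and Lemma 4. For the others $P^I=0$.

In an exact sequence $Q'\to Q\to Q''$, if $u^iQ'=0$ and $u^jQ''=0$, then $u^{i+j}Q=0$. Induction using (F1) therefore gives $u^{m-1}P^{(\eta,b)}=0$. Hence $u^{m-1}x=0$.

Proposition 3(b) now gives $c(u^{m-1}\xi|_L)=0$. But $(u^{m-1}\xi|_L)_d=\xi_{d+m-1}\ne0$, which contradicts $N_d$. ∎

## 5. Non-vanishing in the loop space

Let $L$ be $\mathbb F$-admissible, and let $\mu\in H^n(L;\mathbb F)$ be a generator. We use the following criterion.

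> $(*)$ If some $\zeta\in H^*_{S^1}(\mathcal L_0)$ restricts on the constant loops to a nonzero multiple of $\mu\otimes u^d\in H^*(L)\otimes H^*(BS^1)$, then $L$ has property $N_d$.

Indeed, (V2) shows that $\langle\zeta,\Theta c(\xi)\rangle$ is then a fixed nonzero multiple of $\xi_d$.

Put $\pi=\pi_1(L)$, and let $f:L\to B\pi$ classify the universal cover $\widetilde L$. The free loop space of $\widetilde L$ is an $S^1$-equivariant principal $\pi$-bundle over $\mathcal L_0$. Its Borel construction is classified by a map $ES^1\times_{S^1}\mathcal L_0\to B\pi$. On $BS^1\times L$, this map is homotopic to the projection to $L$ followed by $f$. Consequently:

> $(**)$ For each $y\in H^*(B\pi)$, some $\widetilde y\in H^*_{S^1}(\mathcal L_0)$ restricts on the constant loops to $f^*y\otimes1$.

**Lemma 6.** *If $L$ is aspherical, or $\mathbb F$-admissible and $\mathbb F$-essential, then $L$ has property $N_0$.*

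*Proof.* In the second case $\mu=f^*y$ for some $y$, and $(*)$ applies to $\widetilde y$.

In the first case $L\to\mathcal L_0$ is a homotopy equivalence. By (V1), the map $H^*(L)\to S^{\rm ne}_0$ is an isomorphism. Filtering by powers of $u$ shows that $c$ is an isomorphism too. ∎

The next proposition replaces asphericity.

**Proposition 7.** *Let $\mathbb F=\mathbb F_p$ and let $L$ be $\mathbb F$-admissible. Let $Z\subset L$ be a closed, connected, $\mathbb F$-oriented submanifold of codimension $q\ge1$ with a nowhere vanishing normal vector field. Suppose that $\langle f^*y,[Z]\rangle\ne0$ for some $y\in H^{n-q}(B\pi;\mathbb F)$. Then $L$ has property $N_d$ for*
$$d=\lfloor(p-1)(q-1)/2\rfloor.$$

*Proof.* Let $G=\mathbb Z/p\subset S^1=\mathbb R/\mathbb Z$. Its generator acts on loops by $\gamma\mapsto\gamma(\,\cdot+1/p)$. It acts on $p$-tuples indexed by $\mathbb Z/p$ by $(x_i)\mapsto(x_{i+1})$. Put
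$$V=\Big\{v\in\mathbb R^p:\sum_i v_i=0\Big\},\qquad\Sigma=\{v\in V:\ v_{i+1}-v_i\ge-1/p\text{ for all }i\}.$$
The set $\Sigma$ is a $G$-invariant simplex with $0$ in its interior. Its barycentric coordinates are $v_{i+1}-v_i+1/p$.

The ring $H^*(BG)$ is free over $\mathbb F[u]$ on $1$ and a class $t$ of degree one. Let $e\in H^{p-1}(BG)$ be the Euler class of $V$. If $p=2$, then $e=t$ and $t^2=u$. If $p$ is odd, then $V$ is a sum of $(p-1)/2$ nontrivial complex characters, so $e$ is a nonzero multiple of $u^{(p-1)/2}$. In both cases, multiplication by $e$ is injective on $H^*(L)\otimes H^*(BG)$.

*Step 1: an evaluation map.* Extend the normal vector field to $L$ and rescale it so that its flow $\psi_s$ satisfies $\psi_{1/p}(Z)\cap Z=\varnothing$. Define
$$\Phi:\Sigma\times\mathcal L_0\to L^p,\qquad\Phi(v,\gamma)_i=\psi_{v_i}\big(\gamma(i/p+v_i)\big).$$
This map is $G$-equivariant.

If $v\in\partial\Sigma$, then $v_{i+1}=v_i-1/p$ for some $i$. The $i$-th and $(i+1)$-st evaluation times then coincide, so $\Phi_i=\psi_{1/p}(\Phi_{i+1})$. These two points cannot both lie in $Z$. Thus
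$$\Phi(\partial\Sigma\times\mathcal L_0)\subset L^p\setminus Z^p.$$

*Step 2: division by $e$.* The normal bundle of $Z^p$ is $\mathbb F$-oriented. The action of $G$ preserves this orientation, since either $|G|$ is odd or $\mathbb F=\mathbb F_2$. Let $\tau\in H_G^{pq}(L^p,L^p\setminus Z^p)$ be its equivariant Thom class.

By Step 1, $\Phi^*\tau$ lies in $H_G^{pq}\big((\Sigma,\partial\Sigma)\times\mathcal L_0\big)$. The Thom isomorphism for $V$ gives
$$\Phi^*\tau=\mathrm{Th}(V)\cdot z,\qquad z\in H_G^{pq-(p-1)}(\mathcal L_0).$$
On $\{0\}\times L$, the map $\Phi$ is the diagonal $\mathrm{diag}:L\to L^p$. Therefore
$$e\cdot z|_L=\mathrm{diag}^*\tau\quad\text{in }H^*(L)\otimes H^*(BG).\tag{2}$$

*Step 3: restriction to constant loops.* Let $\nu$ be the normal bundle of $Z$. Near $Z$, the diagonal is the inclusion $\nu\to\nu\otimes\mathbb R^p=\nu\oplus(\nu\otimes V)$, followed by the bundle map to $\nu^{\times p}$ covering the diagonal of $Z$. Hence
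$$\mathrm{diag}^*\tau=\pm\,\mathrm{Th}(\nu)\cdot e_G(\nu\otimes V),$$
where $e_G$ is the equivariant Euler class.

Multiply by $f^*y$. Its restriction to $Z$ has top degree, so only the component of $e_G(\nu\otimes V)$ in $H^0(Z)\otimes H^*(BG)$ contributes. That component is $\pm e^q$. Also, $f^*y\cdot\mathrm{Th}(\nu)$ is a nonzero multiple of $\mu$. Cancelling $e$ in (2), we find
$$(\widetilde y\,z)|_L=\kappa\,\mu\otimes e^{q-1}\quad\text{for some }\kappa\in\mathbb F^\times.\tag{3}$$

*Step 4: from $G$ to $S^1$.* For any $S^1$-space $Y$, the map $ES^1\times_GY\to ES^1\times_{S^1}Y$ is a circle bundle. The class $t$ restricts to a generator of $H^1$ of its fibre $S^1/G$. By the Leray–Hirsch theorem,
$$H_G^*(Y)=H^*_{S^1}(Y)\oplus t\,H^*_{S^1}(Y),$$
naturally in $Y$. Write $\widetilde yz=\zeta_0+t\zeta_1$ accordingly.

The class $e^{q-1}$ is a nonzero multiple of $u^d$ or of $tu^d$. By (3), one of $\zeta_0,\zeta_1$ restricts to a nonzero multiple of $\mu\otimes u^d$. Now apply $(*)$. ∎

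## 6. Proofs of Theorems A and B

*Proof of Theorem A.* (1) Apply Proposition 7 with $Z$ a point and $y=1$. Then apply Proposition 5 with $m=1$.

(2) We claim that $L$ has property $N_d$ for $d=\lfloor(p-1)(n-2)/2\rfloor$. If $n=p=2$, then $d=0$ and we again take $Z$ to be a point.

In the other cases, use $H^1(B\pi;\mathbb F_p)=H^1(L;\mathbb F_p)\ne0$ to choose $y$ and an embedded circle $Z$ with $\langle f^*y,[Z]\rangle\ne0$. For $n\ge3$, the normal bundle has rank at least two, so it has a nowhere vanishing section. For $n=2$ and $p$ odd, it is trivial because $L$ is orientable. Proposition 7 with $q=n-1$ proves the claim. Now apply Proposition 5 with $m=1$.

(3) Put $A=A_{\min}(L)$. The case $A=0$ is trivial. The case $A=\infty$ follows from (1) and the monotonicity of $s_k$ in $k$.

Otherwise $\varphi/A$ is a surjection $\pi_1(L)\to\mathbb Z$. So $H_1(L;\mathbb F_p)\ne0$, and $L$ has property $N_d$ with $d$ as in (2). If $\alpha\in\mathcal C$ and $0<\omega(\alpha)<pA$, then $\varphi(\alpha)/A\in\{1,\dots,p-1\}$. Hence $\alpha$ is nonzero in $H_1(L;\mathbb F_p)$. Proposition 5 applies with $m=p$, and
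$$d+p=\lfloor(p-1)n/2\rfloor+1.\qquad∎$$

*Proof of Theorem B.* Lemma 6 gives property $N_0$, and Proposition 5 with $m=1$ gives the first inequality. If $\omega=d\lambda$, then $\omega(\alpha)=\int_\alpha\lambda$. A class with $\omega(\alpha)\ne0$ is therefore non-torsion in $H_1(L;\mathbb Z)$. So in characteristic zero, Proposition 5 applies for every $m$. ∎

## 7. Applications

Let $M_k$ be the $k$-th smallest of the positive multiples of $a_1,\dots,a_n$, counted with repetition. The following is the computation of [GH], which works over any field.

**Lemma 8.** *For $E=E(a_1,\dots,a_n)$ and every field $\mathbb F$, we have $s_k(E;\mathbb F)\le M_k$.*

*Proof.* Let $M_k<B<b$, with $B$ not a Reeb period. Put $r=\sum\pi|z_i|^2/a_i$. Choose a convex $H=h(r)$ that is a small negative constant on $E$ and reaches slope $B$ just outside $E$, so that all its actions are less than $b$.

The map $\iota_b$ factors through the unfiltered group $HF(H)\cong HF(Br)$. The only orbit of $Br$ is the origin. Its Conley–Zehnder index is $n+2\sum_i\lfloor B/a_i\rfloor\ge n+2k$. Thus $HF(H)$ vanishes in degree $n+2k-2$, which is the degree of $1\otimes u^{-(k-1)}$. ∎

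**Lemma 9** (Mohnke [Mo]). *Let $(W,\lambda)$ be Liouville. Let $\Lambda\subset\partial W$ be a closed connected Legendrian with no Reeb chord of length at most $\ell$. For every $A\in(0,\ell)$, there is a split Lagrangian $\Lambda\times S^1\subset W$ with $A_{\min}=A$.*

*Proof.* The Liouville and Reeb flows embed $\Lambda\times(0,1)_s\times(0,\ell)_t$ in $W$, and $\lambda$ pulls back to $s\,dt$. Take the product of $\Lambda$ with an embedded circle enclosing area $A$. This Lagrangian bounds a disc of area $A$, and the periods of $\lambda$ on it form $A\mathbb Z$. So $\Gamma=A\mathbb Z$, and integration of $\lambda$ gives $\varphi$. ∎

*Proof of Corollary D.* By Theorem A(3) and Lemma 8, every oriented spin Lagrangian in $E$ satisfies
$$A_{\min}(L)\le M_{\lfloor(p-1)n/2\rfloor+1}/p$$
for every prime $p$. Since $M_k/k\to(\sum1/a_i)^{-1}$, letting $p\to\infty$ gives the upper bound.

For the lower bound, intersect $\partial E$ with the Lagrangian subspace $\{z:z_{n+1-i}=\bar z_i\text{ for all }i\}$. The result is a Legendrian sphere. The Reeb flow is $z_i\mapsto e^{2\pi\sqrt{-1}\,t/a_i}z_i$. A chord of length $t$ therefore requires $t(1/a_i+1/a_{n+1-i})\in\mathbb Z$ for some $i$. Lemma 9 gives spin Lagrangians $S^{n-1}\times S^1$ whose minimal areas approach the stated lower bound. ∎

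*Proof of Corollary C.* Let $E_R=E(1,\dots,1,R,\dots,R)$, with $k$ entries equal to $1$ and $R>1$. Every compact subset of the interior of $B^{2k}(1)\times\mathbb C^{n-k}$ lies in the interior of some $E_R$.

If $n<2k$, then $\lfloor n/2\rfloor+1\le k$. Lemma 8 gives $s_{\lfloor n/2\rfloor+1}(E_R;\mathbb F_2)\le1$. Theorem A(3) with $p=2$ then gives $A_{\min}(L)\le1/2$ for every $L$. The lower bound in Corollary D for $E_R$ is $1/2$.

If $n\ge2k$, that lower bound is $R/(R+1)$, which tends to $1$. Chekanov's theorem gives the upper bound $1$. ∎

The ellipsoids $E_R$ with $k=\lfloor n/2\rfloor$ also show that, for $p=2$, the index $\lfloor n/2\rfloor+1$ in Theorem A(3) cannot be lowered.

*Proof of Corollary E.* We may assume that the Legendrian is connected. Its set of chord lengths is closed and bounded away from zero. If it has no chord of length at most $R/2$, it therefore has none of length at most $\ell$, for some $\ell>R/2$. Lemma 9 then gives a Lagrangian in $B^{2n}(R)$ with $A_{\min}>R/2$. After scaling, this contradicts Corollary C.

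If $X$ is convex and contains $B^{2n}(1)$, every closed Reeb orbit on $\partial X$ has period at least $1$ [CW]. So a chord of length at most $R/2<1$ has distinct endpoints.

For optimality we use the higher-dimensional form of the polydisc example in [Ca]. Let $n=2k$, and round the corners of $B^{2k}(1)\times B^{2k}(1+\epsilon)$ slightly. The resulting convex domain lies between $B^{2n}(1)$ and $B^{2n}(2+\epsilon)$. Its boundary contains the Legendrian $\{(z,\bar z):\pi|z|^2=1\}$. Along the trajectories through this Legendrian, the Reeb flow rotates the first factor and fixes the second. Hence every chord is closed. ∎

The corollaries leave the exact value of $C$ for a general ellipsoid open.

## References

[Ab] M. Abouzaid, *Symplectic cohomology and Viterbo's theorem*, arXiv:1312.3354.

[BO] F. Bourgeois, A. Oancea, *$S^1$-equivariant symplectic homology and linearized contact homology*, IMRN (2017).

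[BPS] P. Biran, L. Polterovich, D. Salamon, *Propagation in Hamiltonian dynamics and relative symplectic homology*, Duke Math. J. 119 (2003).

[Ca] D. Cant, *The strong Arnol'd chord conjecture for the boundary of a uniformly convex domain in $\mathbb R^4$*, arXiv:2606.23663.

[Ch] Yu. Chekanov, *Lagrangian intersections, symplectic energy, and areas of holomorphic curves*, Duke Math. J. 95 (1998).

[CM] K. Cieliebak, K. Mohnke, *Punctured holomorphic curves and Lagrangian embeddings*, Invent. Math. 212 (2018).

[CW] C. Croke, A. Weinstein, *Closed curves on convex hypersurfaces and periods of nonlinear oscillations*, Invent. Math. 64 (1981).

[FH] A. Floer, H. Hofer, *Symplectic homology I*, Math. Z. 215 (1994).

[FL] S. Faisal, Y. Li, *Lagrangian capacity and chain level string topology*, arXiv:2606.20051.

[GG] V. Ginzburg, B. Gürel, *Lusternik–Schnirelmann theory and closed Reeb orbits*, Math. Z. 295 (2020).

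[GH] J. Gutt, M. Hutchings, *Symplectic capacities from positive $S^1$-equivariant symplectic homology*, Algebr. Geom. Topol. 18 (2018).

[Gr] Y. Groman, *Boundary depth and deformations of symplectic cohomology*, arXiv:2510.17607.

[GZ] K. Guo, Z. Zhou, *The Arnol'd chord conjecture for $ST^*T^3$*, arXiv:2606.15318.

[Ka] J. Kang, *On the strong Arnold chord conjecture for convex contact forms*, J. Topol. (2026).

[Mo] K. Mohnke, *Holomorphic disks and the chord conjecture*, Ann. of Math. 154 (2001).

[V1] C. Viterbo, *A new obstruction to embedding Lagrangian tori*, Invent. Math. 100 (1990).

[V2] C. Viterbo, *Functors and computations in Floer homology with applications*, Part I, Geom. Funct. Anal. 9 (1999); Part II, arXiv:1805.01316.

[Zha] J. Zhao, *Periodic symplectic cohomologies and obstructions to exact Lagrangian immersions*, PhD thesis, Columbia University, 2016.

[Zho] Z. Zhou, *On the minimal symplectic area of Lagrangians*, arXiv:2012.03134.
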